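\documentclass[a4paper,reqno,11pt]{article}
\usepackage[hmargin=2.2cm,vmargin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}
\usepackage[T1]{fontenc}

\def\Re{\mathrm{Re}\,}
\def\Im{\mathrm{Im}\,}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\HH{\mathcal H}
\def\DD{\mathcal D}
\def\d{\mathrm d}
\def\e{\mathrm e}
\def\i{\mathrm i}
\def\pa{\partial}
\def\Ai{\mathrm{Ai}}
\def\Bi{\mathrm{Bi}}
\def\Ci{\mathrm{Ci}}
\def\la{\lambda}
\def\vp{\varphi}
\def\eps{\varepsilon}
\def\wto{\rightharpoonup}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Roman{theoremintro}}
\numberwithin{equation}{section}

\begin{document}

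\title{A nonlinear Plancherel theorem\\ for the Stark and cylindrical KdV equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the inverse spectral problem for the Stark operator on the line with a square integrable potential. The logarithm of the spectral density defines a norm-preserving homeomorphism from $L^2(\R)$ onto the Sobolev space $\dot H^{1/2}(\R)$. We deduce that the cylindrical Korteweg--de\,Vries equation is globally linearized on $L^2(\R)$, and that every weak solution of finite energy is the second logarithmic derivative of a renormalized multiplicative statistic of the Airy point process. This also gives a strong Szeg\H o theorem for the Airy process in the class $\dot H^{1/2}$. Finally, we obtain the asymptotics of all finite energy solutions at both ends of the time axis. Up to one time-dependent phase, the two ends are connected by the inverse spectral transform of the Zakharov--Shabat system.
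\end{abstract}

\section{Introduction}

The cylindrical Korteweg--de\,Vries (cKdV) equation
\be\label{cKdV}
\pa_TV+\frac1{12}\pa_X^3V+V\pa_XV+\frac1{2T}V=0,\qquad X\in\R,\ T>0,
\ee
is an isospectral flow for the Stark operator. Some of its solutions are built from gap probabilities and J\'anossy densities of thinnings of the Airy point process \cite{CCR,CGRT}. Claeys, Glesner, Ruzza, and Tarricone \cite{CGRT} observed that the thinning function plays the part of scattering data, and compared their construction with the inverse scattering theory for rapidly decaying solutions. Two basic questions arise. Which solutions of \eqref{cKdV} come from the Airy process? And what exactly are the scattering data of a natural class of solutions?

\medskip

We answer both questions for solutions of finite energy, that is, with $V(\cdot,T)\in L^2(\R)$. The energy $T\int V^2\d X$ is formally conserved, and it is invariant under the scaling of \eqref{cKdV}, so this class is critical. We show that all its members come from the Airy process, and that their scattering data fill a Hilbert space, whose norm is the energy. No smallness, smoothness, or weighted decay is assumed. We first introduce the objects involved, then recall what is known about them, and then state the results.

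\subsubsection*{Multiplicative statistics of the Airy point process and spectral measures}

Let $\E_{X,T}$ be the expectation for the determinantal point process $\la_1>\la_2>\cdots$ with kernel
\be
K^\Ai_{X,T}(\la,\mu):=T^{-\frac13}K^\Ai\bigl(T^{-\frac13}(\la+X),T^{-\frac13}(\mu+X)\bigr),\qquad K^\Ai(\la,\mu):=\int_0^\infty\Ai(\la+r)\Ai(\mu+r)\,\d r .
\ee
All potentials, solutions, and test functions are real unless we say otherwise. For $f\in C_c^\infty(\R)$ we set
\be\label{defJ}
J_f(X,T):=\E_{X,T}\prod_j\e^{f(\la_j)}=\det\bigl(1+(\e^f-1)K^\Ai_{X,T}\bigr),\qquad
Z_f:=\sum_jf(\la_j)-\E_{X,T}\sum_jf(\la_j).
\ee
When $f\leq0$, $J_f$ is the gap probability of the process thinned with the function $\sigma=1-\e^f$. We denote by $\HH$ the space of $f\in L^2_{\rm loc}(\R)$, modulo constants, for which
\be
\|f\|_\HH^2:=\frac1{8\pi^2}\iint_{\R^2}\Bigl(\frac{f(\la)-f(\mu)}{\la-\mu}\Bigr)^2\d\la\,\d\mu=\frac1{4\pi}\int_\R\bigl(|\pa|^{\frac12}f\bigr)^2\d\la
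\ee
is finite. This is the homogeneous Sobolev space $\dot H^{1/2}(\R)$.

For $v\in L^2(\R)$, consider the Stark operator $H=-\pa_s^2+s-2v(s)$ on $L^2(\R)$ and the Stark equation
\be\label{Stark}
\bigl(\pa_s^2+2v(s)-s\bigr)\vp(\la;s)=\la\,\vp(\la;s).
\ee
In general no solution is asymptotic to $\Ai(\la+s)$ as $s\to+\infty$. We call a real family of solutions \emph{normalized} if each $\vp(\la;\cdot)$, $\la\in\R$, is square integrable at $+\infty$ and
\be\label{normalized}
\frac{\vp(\la;s)}{\vp(0;s)}\sim\frac{\Ai(\la+s)}{\Ai(s)},\qquad s\to+\infty .
\ee
The \emph{spectral measure} of $v$ is the locally finite measure $\rho$ on $\R$ such that
\be\label{Parseval}
\int_\R(Fu)^2\,\d\rho=\int_\R u^2\,\d s\quad\text{for all }u\in C_c^\infty(\R),\qquad (Fu)(\la):=\int_\R\vp(\la;s)u(s)\,\d s .
\ee
We show in Section~\ref{sec:prelim} that $\vp$ and $\rho$ exist, and are unique up to constant factors. For $v=0$, $\rho$ is the Lebesgue measure.

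\subsubsection*{Known results concerning scattering theory and Airy determinants}

We use the following result from \cite[Theorem~1.3]{CCR}, written in the variables of \cite{CGRT}.

\begin{theorem}\label{thm:CCR}
If $\sigma\in C_c^\infty(\R)$ and $0\leq\sigma\leq1$, then $V=\pa_X^2\log\det(1-\sigma K^\Ai_{X,T})$ solves \eqref{cKdV}.
\end{theorem}

The theorem holds for a larger class of $\sigma$, which includes the one related to the Kardar--Parisi--Zhang equation \cite{ACQ}. Tail asymptotics were obtained in \cite{CCR,ChCR}, and Darboux transformations in \cite{CGRT}. Recently, Quastel and Rodriguez \cite{QR} represented broad classes of solutions of KP-II, including those in $L^2(\R^2)$, as path integrals over the Airy line ensemble in which the initial datum acts as a potential. Their method bypasses scattering data. Solutions of \eqref{cKdV} correspond to KP-II solutions which are constant along parabolas, and so do not lie in $L^2(\R^2)$.

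Inverse scattering for the Stark operator goes back to \cite{CD,GH,KK}. For Schwartz data, Its and Sukhanov developed it into a Riemann--Hilbert method \cite{IS0} and obtained large time asymptotics for \eqref{cKdV} \cite{IS1,IS2}. For slowly decaying potentials there are results on the preservation of absolutely continuous spectrum \cite{CK,Killip}, and for compactly supported ones there are trace formulas \cite{Korotyaev}. We are not aware of a previous characterization of the spectral measures of $L^2$ potentials. The models for such a characterization are the Killip--Simon theorem for Jacobi matrices \cite{KS} and the Golinskii--Ibragimov form of the strong Szeg\H o theorem \cite{GI}, \cite[Chapter~6]{Simon}.

\subsubsection*{New results for solutions of finite energy}

Our main result is the solution of the direct and inverse spectral problems in $L^2$.

\begin{theoremintro}\label{thm:I}
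For every $v\in L^2(\R)$, the spectral measure has the form $\e^{f(\la)}\d\la$ with $f\in\HH$, and
\be\label{sumrule}
\int_\R v(s)^2\,\d s=\frac1{8\pi^2}\iint_{\R^2}\Bigl(\frac{f(\la)-f(\mu)}{\la-\mu}\Bigr)^2\d\la\,\d\mu .
\ee
The map $\Phi:v\mapsto f$ is a bijection from $L^2(\R)$ onto $\HH$. Both $\Phi$ and $\Phi^{-1}$ are continuous in norm and weakly sequentially continuous.
\end{theoremintro}

The proof is given in Section~\ref{sec:proofI}. In particular, $H$ has purely absolutely continuous spectrum, and \eqref{sumrule} contains no contribution from bound states.

We now restore the time variable. For $f\in\HH$, define
\be\label{defV}
V_f(X,T):=T^{-\frac23}\,v_T(T^{-\frac13}X),\qquad v_T:=\Phi^{-1}\bigl(f(T^{\frac13}\,\cdot)\bigr).
\ee
We also need a linear transform. For $f\in C_c^\infty(\R)$, let
\be\label{defU}
U_f(X):=\frac1{2\pi}\int_{-\infty}^{-X}\frac{f'(\la)}{\sqrt{-X-\la}}\,\d\la=\frac1{2\sqrt\pi}\bigl(\pa^{\frac12}f\bigr)(-X).
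\ee
The half derivative has symbol $(\i\xi)^{1/2}$, so $f\mapsto U_f$ extends to a unitary map from $\HH$ onto $L^2(\R)$. A \emph{weak solution} on an open interval $I\subset(0,\infty)$ is a function in $L^\infty_{\rm loc}(I;L^2(\R))$ which satisfies \eqref{cKdV} in the sense of distributions, with $V\pa_XV=\frac12\pa_X(V^2)$.

\begin{theoremintro}\label{thm:II}
{\bf (i)} For every $f\in\HH$, $V_f$ is a weak solution on $(0,\infty)$, and $T\|V_f(\cdot,T)\|_2^2=\|f\|_\HH^2$. The map $(f,T)\mapsto V_f(\cdot,T)\in L^2(\R)$ is continuous.

\noindent{\bf (ii)} Every weak solution, on any interval, equals $V_f$ for a unique $f\in\HH$.

\noindent{\bf (iii)} As $T\to0$, we have $\sqrt T\,V_f(\cdot,T)\to U_f$ in $L^2(\R)$.
\end{theoremintro}

Thus \eqref{cKdV} is globally and unconditionally well posed in $L^2$, also when $\sqrt T\,V$ is prescribed at the singular time $T=0$. The next result shows that all these solutions come from the Airy process. Write $\mathfrak a(z):=\int_z^\infty\Ai(y)\,\d y$ and $c_0:=\sup_\R|\mathfrak a|<\infty$.

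\begin{theoremintro}\label{thm:III}
For all $X\in\R$ and $T>0$, the map $f\mapsto Z_f$ extends to a bounded linear map from $\HH$ to the square integrable random variables. For every $f\in\HH$,
\begin{align}
\label{rep}
V_f(X,T)&=T^{-\frac12}\,\e^{-\frac T{12}\pa_X^3}U_f+\pa_X^2\log\E_{X,T}\,\e^{Z_f}\qquad\text{as distributions in }X,\\
\label{Duhamel}
\log\E_{X,T}\,\e^{Z_f}&=\frac1{2\sqrt T}\int_0^T\!\!\int_\R\mathfrak a\Bigl(\frac{4^{\frac13}(X-X')}{(T-S)^{\frac13}}\Bigr)V_f(X',S)^2\,\d X'\,\sqrt S\,\d S .
\end{align}
Consequently, $0\leq\log\E_{X,T}\,\e^{Z_f}\leq c_0\|f\|_\HH^2$, and
\be\label{Szego}
\lim_{X\to-\infty}\log\E_{X,T}\,\e^{Z_f}=\|f\|_\HH^2,\qquad\lim_{T\to0}\log\E_{X,T}\,\e^{Z_f}=\int_X^\infty U_f(X')^2\,\d X' .
\ee
\end{theoremintro}

Theorems~\ref{thm:II} and~\ref{thm:III} are proved in Section~\ref{sec:flow}. For $f\in C_c^\infty(\R)$, the first term in \eqref{rep} is the second derivative of the mean of $\sum_jf(\la_j)$, and \eqref{rep} reads $V_f=\pa_X^2\log J_f$.

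\begin{remark}
The first limit in \eqref{Szego} is a strong Szeg\H o theorem, valid whenever its right-hand side is finite. The second extends the asymptotic formula of Basor and Widom \cite{BW} to all real $f\in\HH$. The splitting \eqref{rep} into a linear wave and a centered expectation has the same shape as the $L^2(\R^2)$ formula of \cite{QR}. Here, however, there is a single point process, and the test function is the spectral datum.
\end{remark}

Our last result concerns $T\to\infty$. Let $\DD$ be the complex space $L^2((0,\infty),r\,\d r)$. For $A\in\DD$, consider the Zakharov--Shabat system, written in real Dirac form as
\be\label{Dirac}
\Omega\,\pa_rY=\bigl(\la+\Sigma(A(r))\bigr)Y,\qquad
\Omega:=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad\Sigma(A):=\begin{pmatrix}\Re A&\Im A\\ \Im A&-\Re A\end{pmatrix}.
\ee
Its boundary conditions at $r=0$ and its spectral measures are described in Section~\ref{sec:Dirac}.

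\begin{theoremintro}\label{thm:IV}
Let $f\in\HH$. There is $A\in\DD$, unique up to a constant factor of modulus one, such that $\e^f\d\la$ is a spectral measure of \eqref{Dirac}. It satisfies $\|A\|_\DD=\|f\|_\HH$. Moreover, there is a real function $\theta(T)$ such that, as $T\to\infty$,
\be\label{longtime}
V_f(X,T)=\frac{1_{X<0}}T\,\Re\Bigl[A\Bigl(\sqrt{|X|/T}\Bigr)\exp\Bigl(\frac{4\i|X|^{\frac32}}{3T^{\frac12}}+\i\theta(T)\Bigr)\Bigr]+o_{L^2}\bigl(T^{-\frac12}\bigr).
\ee
Every $A\in\DD$ arises from some $f\in\HH$.
\end{theoremintro}

The error in \eqref{longtime} is negligible compared with $\|V_f(\cdot,T)\|_2$. So every finite energy solution disperses completely, and the passage from the linear datum $U_f$ at $T=0$ to the profile $A$ at $T=\infty$ is an inverse Zakharov--Shabat transform. We do not compute $\theta(T)$ and do not claim that it converges. Theorem~\ref{thm:IV} is a finite energy counterpart of the results of \cite{IS1,IS2} for Schwartz data. The appearance of \eqref{Dirac} agrees with its role for deformed sine kernel determinants \cite{CT}.

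\begin{remark}
In \cite{CGRT}, inserting points $\nu_1,\dots,\nu_m$ multiplies the weight $1-\sigma$ by $\prod_j(\la-\nu_j)^2$. The function $\log|\la-\nu|$ misses $\HH$ by a logarithmic divergence, just as the tails of order $|X|^{-1/2}$ found there miss $L^2$. These J\'anossy solutions, and those for which $\sigma\to1$ exponentially fast at $+\infty$, have infinite energy and are not covered by our theorems.
\end{remark}

\subsubsection*{Methodology and outline}

In Section~\ref{sec:prelim} we construct the spectral measure, show that it depends continuously on $v$ in the weak topology, and show that it determines $v$. In Section~\ref{sec:char} we prove \eqref{sumrule} twice: for $v\in C_c^\infty$ by a contour integration of Green's functions, and for $f\in C_c^\infty$ by integrating the trace formula of \cite{ACQ,CCR} for Airy determinants. By lower semicontinuity, each case extends to one inequality in \eqref{sumrule}, and the two together give Theorem~\ref{thm:I}. This use of semicontinuity follows \cite{KS}. We then turn to the flow. In Section~\ref{sec:asym} we show that the Stark equation homogenizes to \eqref{Dirac} as $T\to\infty$. The identity \eqref{sumrule} forbids any loss of energy in this limit, which turns weak convergence into strong convergence.

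\section{Preliminaries on Stark operators}\label{sec:prelim}

We write $q=-2v$, $H_0=-\pa_s^2+s$, and $H=H_0+q$. Further, $\langle z\rangle=(1+|z|^2)^{1/2}$, $\C_+$ is the upper half-plane, and $W(\vp,\psi)=\vp\psi'-\vp'\psi$, where primes on solutions are $s$-derivatives.

\subsection{The space \texorpdfstring{$\HH$}{H}}

We recall some standard facts. The space $\HH$ is a Hilbert space in which $C_c^\infty(\R)$ is dense, and dilations act on it as a strongly continuous unitary group. The Poisson extension $\mathcal Pf$ satisfies Douglas' formula
\be\label{Douglas}
\iint_{\C_+}|\nabla\mathcal Pf|^2=4\pi\|f\|_\HH^2 .
\ee
Hence the functionals $f\mapsto\mathcal Pf(\la)-\mathcal Pf(\i)$, $\la\in\C_+$, are continuous on $\HH$ and separate its points. If $f_n$ is bounded in $\HH$ and $\int_0^1f_n=0$, then $f_n$ is precompact in $L^2_{\rm loc}$, and $\e^{f_n}$ is bounded in $L^2_{\rm loc}$ by Trudinger's inequality \cite{Ozawa}.

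\begin{lemma}\label{lem:exp}
Let $f_n$ be bounded in $\HH$, let $c_n>0$, and suppose that $c_n\e^{f_n}\d\la\to\rho\neq0$ vaguely. Then $f_n$ converges weakly in $\HH$, and $\rho=\e^f\d\la$ for a representative $f$ of the limit.
\end{lemma}
\begin{proof}
We may assume that $\int_0^1f_n=0$. If $f_n\wto f$ along a subsequence, then $\e^{f_n}\to\e^f$ in $L^1_{\rm loc}$ along it. Therefore $c_n$ tends to a positive limit $c$, and $\rho=c\,\e^f\d\la$. This determines $f$ in $\HH$.
\end{proof}

\subsection{Green's functions}

Let $\Ci:=\Bi-\i\Ai$. For $\la\in\C_+$, the kernel of $(H_0+\la)^{-1}$ is
\[
G_0(s,y;\la)=\pi\,\Ai(\max(s,y)+\la)\,\Ci(\min(s,y)+\la).
\]
The asymptotics of the Airy functions give, for $\Im\la\geq0$ and $k=0,1$,
\be\label{G0}
|\pa_s^kG_0(s,y;\la)|\leq C\langle s+\la\rangle^{\frac k2-\frac14}\langle y+\la\rangle^{-\frac14}\exp\Bigl(-\Bigl|\int_s^y\Re\sqrt{z+\la}\,\d z\Bigr|\Bigr).
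\ee
For $\la$ in a compact subset of $\C_+$ we have $\Re\sqrt{z+\la}\geq c\langle z\rangle^{-1/2}$, so $G_0$ and $\pa_sG_0$ are bounded on $\R^2$. Since $\Im\la\,\|G_0(\cdot,y)\|_2^2=|\Im G_0(y,y)|$, the operator $q(H_0+\la)^{-1}$ is Hilbert--Schmidt for $q\in L^2$. Hence $H$, like $H_0$, is essentially self-adjoint on $C_c^\infty(\R)$. In particular, normalized solutions are unique up to a constant factor.

Let $G$ be the kernel of $(H+\la)^{-1}$, and put $g(s;\la):=G(s,s;\la)$. The identity $G=G_0-G_0qG$ gives
\[
\|G(\cdot,y)\|_\infty+\|\pa_sG(\cdot,y)\|_\infty\leq C+C\|q\|_2\|G(\cdot,y)\|_2 .
\]
As $\Im\la\,\|G(\cdot,y)\|_2^2\leq\|G(\cdot,y)\|_\infty$, we conclude that
\be\label{gbound}
\|g\|_\infty+\|\pa_sg\|_\infty\leq C,
\ee
uniformly for $q$ in bounded subsets of $L^2$ and $\la$ in compact subsets of $\C_+$.

Now let $q\in C_c^\infty(\R)$. Let $\vp$ and $\psi$ be the solutions of \eqref{Stark} which equal $\Ai(s+\la)$ to the right of $\operatorname{supp}q$, and $\Ci(s+\la)$ to its left, respectively. With the entire function $a(\la)=a(\la;q):=\pi W(\vp,\psi)$ we have
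\be\label{Gcompact}
G(s,y;\la)=\vp(\la;s)\chi(\la;y)\quad(y\leq s),\qquad\chi:=\pi\psi/a .
\ee
By self-adjointness, $a$ has no zeros in $\C_+$. For real $\la$, write $\vp=\alpha\Ai+\beta\Bi$ to the left of the support. Then $a=\alpha+\i\beta\neq0$, and
\be\label{Imchi}
\Im\chi=-\pi|a|^{-2}\vp .
\ee
By Stone's formula, \eqref{Parseval} holds with $\d\rho=|a|^{-2}\d\la$. Differentiating Wronskians gives the first of the identities
\be\label{vara}
\delta\log a=\int_\R g\,\delta q\,\d s,\qquad\pa_\la\log a=-\int_\R g\,q'\,\d s .
\ee
The second follows from the first, because $a(\la;q(\cdot+c))=a(\la-c;q)$.

\subsection{Normalized solutions and spectral measures}

\begin{lemma}\label{lem:phi}
Fix $M>0$. For each $q$ with $\|q\|_2\leq M$ one can choose a normalized solution $\vp$ such that the following holds.
\begin{itemize}
\item[(a)] $\vp$ and $\vp'$ are entire in $\la$, and $\vp(\la;\cdot)$ is square integrable at $+\infty$. For $s$ in a compact set,
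\[
\exp(-C\langle\la\rangle^{\frac32})\leq|\vp|+|\vp'|\leq\exp(C\langle\la\rangle^{\frac32}),
\]
where $C$ depends only on $M$ and on this set.
\item[(b)] For fixed $s$, as $\la\to\infty$ along a non-real ray, $\log|\vp/\Ai(\la+s)|=O(\sqrt{\log|\la|})$ and $\vp'/\vp\sim-\sqrt\la$.
\item[(c)] If $q_k\wto q$ and $\|q_k\|_2\leq M$, then $\vp_k\to\vp$ locally uniformly in $(\la,s)$.
\end{itemize}
\end{lemma}
\begin{proof}
Suppose that the half-line $\la+[s_0,\infty)$ lies in the region $\{|\arg z|\leq\pi-\delta,\ |z|\geq Z\}$, and put $\kappa(s)=|s+\la|^{1/2}$. If $Z$ is large, then for $y\geq s\geq s_0$,
\[
\kappa(y)\geq c\,\kappa(s),\qquad\Bigl|\frac{\Ai(y+\la)}{\Ai(s+\la)}\Bigr|^2\leq\exp\Bigl(-c\int_s^y\kappa\Bigr),\qquad c=c(\delta)>0 .
\]
We look for $n=\vp'/\vp-(\Ai'/\Ai)(s+\la)$ as a solution of the integrated Riccati equation
\be\label{Riccati}
n=B(n^2-q),\qquad(Bu)(s):=\int_s^\infty\frac{\Ai(y+\la)^2}{\Ai(s+\la)^2}\,u(y)\,\d y .
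\ee
On $(s_0,\infty)$, let $N(n):=\|\kappa n\|_2+\|\kappa^{1/2}n\|_\infty$. The Schur test and the Cauchy--Schwarz inequality give $N(Bu)\leq C\|u\|_2$. Moreover,
\[
\|n^2-\tilde n^2\|_2\leq Z^{-\frac34}\bigl(N(n)+N(\tilde n)\bigr)N(n-\tilde n).
\]
So, for $Z=Z(M,\delta)$ large, \eqref{Riccati} has a unique solution $n(\la;s)$ with $N(n)\leq2CM$. It is analytic in $\la$. By uniqueness, it does not depend on $s_0$ or $\delta$.

Let $s_*=3Z(M,\pi/2)$. For $R\geq s_*$ and $|\mu|\leq R/2$, Cauchy--Schwarz gives $\int_R^{2R}|n(\mu;s)|\,\d s\leq CM$. We apply Cauchy's formula on the circle $|\mu|=R/2$, and then sum over dyadic multiples of $R$. This yields
\be\label{tail}
\int_R^\infty|n(\la;s)-n(0;s)|\,\d s\leq CM\frac{|\la|}R,\qquad R\geq R_\la:=4|\la|+s_* .
\ee
For $s\geq R_\la$ define
\[
\vp(\la;s):=\Ai(\la+s)\exp\Bigl(\int_{s_*}^sn(0;y)\,\d y-\int_s^\infty\bigl(n(\la;y)-n(0;y)\bigr)\d y\Bigr),
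\]
and continue $\vp$ to all $s$ as a solution of \eqref{Stark}. The exponent is $O(\sqrt{\log s})$, by Cauchy--Schwarz and \eqref{tail}. So $\vp$ is normalized and entire, and the bounds in (a) hold at $s=R_\la$. Gronwall's inequality for the vector $(\vp,\langle\la\rangle^{-1/2}\vp')$ carries them to compact sets.

Along a non-real ray, $n(\la;\cdot)$ is defined on all of $[s,\infty)$ for large $|\la|$, and $\kappa^2\geq c|\la|$ there. Hence $n(\la;s)=O(|\la|^{-1/4})$ and $\int_s^{R_\la}|n(\la;y)|\,\d y=O(1)$, which proves (b).

For (c), fix $\la$. The functions $n_k$ are bounded in $H^1_{\rm loc}$, and every locally uniform limit point solves \eqref{Riccati} with the same bound on $N$. So $n_k\to n$ locally uniformly. By \eqref{tail}, $\vp_k$ and $\vp_k'$ converge at $s=R_\la$. They then converge locally uniformly in $s$, since solutions of linear equations depend continuously on the coefficients in the weak topology of $L^2_{\rm loc}$. Local uniformity in $\la$ follows from (a).
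\end{proof}

The first part of the next lemma belongs to singular Weyl--Titchmarsh theory \cite{GZ,KST}. We include the short proof, because its compactness argument is used again in Section~\ref{sec:asym}.

\begin{lemma}\label{lem:rho}
For $q\in L^2$ and $\vp$ as in Lemma~\ref{lem:phi}, exactly one locally finite measure $\rho$ satisfies \eqref{Parseval}, and
\be\label{specthm}
\langle u,(H+z)^{-1}u\rangle=\int_\R\frac{(Fu)(\la)^2}{z-\la}\,\d\rho(\la),\qquad u\in C_c^\infty(\R),\ z\notin\R .
\ee
If $q_k\wto q$ and $\|q_k\|_2\leq M$, then $\rho_k\to\rho$ vaguely.
\end{lemma}
\begin{proof}
If $\rho$ satisfies \eqref{Parseval}, then $F$ extends to an isometry from $L^2(\R)$ to $L^2(\rho)$. The extension is still given by the integral in \eqref{Parseval} when the support of $u$ is bounded below. On the core $C_c^\infty(\R)$ we have $FHu=-\la Fu$, and this implies \eqref{specthm}. The entire functions $Fu$ have no common zero, so \eqref{specthm} determines $\rho$.

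Suppose that $q_k\wto q$ and that each $\rho_k$ exists. Then $F_ku\to Fu$ locally uniformly, so the measures $\rho_k$ are locally uniformly bounded. Also, $\int\la^2(F_ku)^2\d\rho_k=\|(H_0+q_k)u\|_2^2$ is bounded. Hence every vague limit point of $\rho_k$ satisfies \eqref{Parseval} for $q$. This proves the convergence, and it proves existence on taking $q_k\in C_c^\infty(\R)$.
\end{proof}

\subsection{Uniqueness in the inverse problem}

We adapt Bennewitz's proof of the Borg--Marchenko theorem \cite{Bennewitz}; see also \cite{KST}.

\begin{proposition}\label{prop:unique}
Two potentials $q_1,q_2\in L^2(\R)$ with proportional spectral measures are equal.
\end{proposition}
\begin{proof}
Rescale $\vp_1$ and $\vp_2$ so that the two measures are the same measure $\rho$. For $\la\notin\R$, let $\chi_j$ be the solution which is square integrable at $-\infty$ and satisfies $W(\vp_j,\chi_j)=1$. Then $g_j=\vp_j\chi_j$. Fix $s$ and consider
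\be\label{defE}
E(\la):=\vp_1\chi_2-\vp_2\chi_1=\frac{\vp_1}{\vp_2}\,g_2-\frac{\vp_2}{\vp_1}\,g_1 .
\ee

We claim that $E$ extends to an entire function. Near $\la_0\in\R$, choose solutions $\vartheta_j$ which are analytic in $\la$ and satisfy $W(\vp_j,\vartheta_j)=1$, and write $\chi_j=\vartheta_j+b_j(\la)\vp_j$. Take $u$ with $F_ju(\la_0)\neq0$. Modulo functions analytic near $\la_0$, the two sides of \eqref{specthm} at $z=\la$ are
\[
b_j(\la)\,(F_ju)(\la)^2\qquad\text{and}\qquad(F_ju)(\la)^2\int_{|\mu-\la_0|<1}\frac{\d\rho(\mu)}{\la-\mu}.
\]
Thus $b_2-b_1$ is analytic near $\la_0$, and so is $E=\vp_1\vartheta_2-\vp_2\vartheta_1+(b_2-b_1)\vp_1\vp_2$.

The functions $-g_j$ and $-\vp_j'/\vp_j$ map $\C_+$ to itself, so they are $O(\langle\la\rangle^2/|\Im\la|)$. Since
\[
|\chi_j|\bigl(|\vp_j|+|\vp_j'|\bigr)=|g_j|\bigl(1+|\vp_j'/\vp_j|\bigr),
\]
Lemma~\ref{lem:phi}(a) gives $|E|\leq\exp(C\langle\la\rangle^{3/2})/|\Im\la|^2$. The sub-mean value inequality for $\log|E|$ on unit discs shows that $E$ has order at most $3/2$.

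Next, $1/g_j=\chi_j'/\chi_j-\vp_j'/\vp_j$, and the imaginary parts of $\chi_j'/\chi_j$ and $-\vp_j'/\vp_j$ have the same sign. By Lemma~\ref{lem:phi}(b), $g_j=O(|\la|^{-1/2})$ and $|\vp_1/\vp_2|=|\la|^{o(1)}$ along each non-real ray. So $E\to0$ along each such ray, and $E=0$ by the Phragm\'en--Lindel\"of principle.

Hence $\chi_1/\vp_1=\chi_2/\vp_2$ for all $s$ and all $\la\notin\R$. Differentiating in $s$ gives $\vp_1^2=\vp_2^2$, and therefore $q_1=q_2$.
\end{proof}

\section{Spectral characterization of finite energy solutions}\label{sec:char}

\subsection{Compactly supported potentials}

The following computation is related to the evaluation of Poisson brackets of scattering data in \cite{ZF}.

\begin{proposition}\label{prop:direct}
Let $q=-2v\in C_c^\infty(\R)$ and $f=-2\log|a|$. Then $\|f\|_\HH=\|v\|_2$.
\end{proposition}
\begin{proof}
We consider the potentials $tq$ with $0\leq t\leq1$, and denote $t$-derivatives by dots. By \eqref{G0} and the Neumann series, $G_0=O(|\la|^{-1/2})$ and $G-G_0=O(|\la|^{-1})$ as $\la\to\infty$ in the closed upper half-plane, uniformly in $t$ and for $s,y$ in a compact set. Along each ray in $\C_+$ we have $2\sqrt\la\,g(s)\to1$, and $\sqrt\la\,G(s,y)\to0$ if $s\neq y$.

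Write $\log a=\xi+\i\eta$, with the branch which vanishes at $t=0$. By \eqref{vara}, the functions $\log a$, $\pa_t\log a$, and $\pa_\la\log a$ are $O(|\la|^{-1/2})$. Also $\sqrt\la\,\pa_\la\log a\to0$ along rays, because $\int q'=0$. In particular $\xi$ is bounded, so at $t=1$ it equals $-\frac12\mathcal Pf$. We apply Green's formula to a half-disc of radius $R$. The integral of $\xi\,\d\eta$ over the arc tends to $0$ by bounded convergence, and \eqref{Douglas} gives
\be\label{IR}
\pi\|f\|_\HH^2=\lim_{R\to\infty}I_R(1),\qquad I_R(t):=\int_{-R}^R\xi\,\pa_\la\eta\,\d\la .
\ee
Integration by parts gives $\dot I_R=\int_{-R}^R(\dot\xi\,\pa_\la\eta-\dot\eta\,\pa_\la\xi)\,\d\la+O(R^{-1})$. By \eqref{vara},
\[
\dot\xi\,\pa_\la\eta-\dot\eta\,\pa_\la\xi=-t\iint q(s)q'(y)\bigl[\Re g(s)\,\Im g(y)-\Re g(y)\,\Im g(s)\bigr]\d s\,\d y .
\]
For real $\la$ and $y<s$, \eqref{Gcompact} and \eqref{Imchi} give $\Im[G(s,y)^2]=2\,\Im g(s)\,\Re g(y)$. Therefore the square bracket equals
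\[
\operatorname{sgn}(s-y)\,\Im\bigl[g(s)g(y)-G(s,y)^2\bigr].
\]
The function $g(s)g(y)-G(s,y)^2$ is analytic in $\C_+$ and is $O(|\la|^{-1})$. For $s\neq y$ it is asymptotic to $1/(4\la)$ along rays. Deforming $[-R,R]$ to the arc, we see that its integral converges boundedly to $-\i\pi/4$. Hence, boundedly in $t$,
\[
\dot I_R(t)\to\frac{\pi t}4\iint q(s)q'(y)\operatorname{sgn}(s-y)\,\d s\,\d y=\frac{\pi t}2\|q\|_2^2 .
\]
Since $I_R(0)=0$, the limit in \eqref{IR} is $\frac\pi4\|q\|_2^2=\pi\|v\|_2^2$.
\end{proof}

\subsection{Airy determinants}\label{sec:det}

\begin{proposition}\label{prop:inverse}
Let $f\in C_c^\infty(\R)$ and $v(s):=\pa_s^2\log J_f(s,1)$. Then $\|v\|_2=\|f\|_\HH$, and $\e^f\d\la$ is the spectral measure of $v$.
\end{proposition}
\begin{proof}
\emph{Step 1: differential identities.} This step follows Tracy and Widom \cite{TW}; for $f\leq0$ its conclusions are in \cite{CCR,CGRT}. Put $w=\e^f$ and $h=w-1$, and let $I$ be a compact interval containing $\operatorname{supp}f$. The operator $K=K^\Ai_{s,1}$ is an orthogonal projection on $L^2(\R)$, and $KwK\geq(\inf w)K$. Let $L$ be the inverse of $KwK$ on the range of $K$, extended by zero. Then
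\be\label{Lfacts}
\|L\|\leq1/\inf w,\qquad LwL=L,\qquad\mathcal R:=(1+Kh)^{-1}=1-Lh,\qquad L=\mathcal RK .
\ee
In particular, $\mathcal R$ acts on $L^2_{\rm loc}$, and it is bounded on $L^2(I)$ uniformly in $s$. Write $\mathsf A=\Ai(\cdot+s)$ and $\mathsf A'=\Ai'(\cdot+s)$, and define
\[
\vp=\mathcal R\mathsf A,\qquad\psi=\mathcal R\mathsf A',\qquad p=\langle h\vp,\mathsf A\rangle,\qquad n=\langle h\vp,\mathsf A'\rangle=\langle h\psi,\mathsf A\rangle .
\]
From $\pa_sK=-\mathsf A\otimes\mathsf A$ we get $\pa_s\mathcal R=\vp\otimes h\vp$, $\pa_sL=-\vp\otimes\vp$, and $\pa_s\log J_f=-p$. From $[\la,K]=\mathsf A\otimes\mathsf A'-\mathsf A'\otimes\mathsf A$ we get $\mathcal R(\la\mathsf A)=(\la+n)\vp-p\psi$. It follows that
\[
\vp'=\psi+p\vp,\qquad\psi'=(\la+s+2n)\vp-p\psi,\qquad p'=2n+p^2 .
\]
Hence $\vp''=(\la+s+2p')\vp$, which is \eqref{Stark} with $v=-p'$.

As $s\to+\infty$, the function $\log J_f$ and its derivatives decay faster than exponentially. Moreover, $\vp=\mathsf A-Kh\vp\sim\Ai(\la+s)$, because $|K(\la,\mu)|\leq\Ai(\la+s)\int_s^\infty\Ai(\mu+y)\,\d y$ for large $s$. So $\vp$ is normalized, and
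\be\label{Lint}
L(\la,\mu)=\int_s^\infty\vp(\la;y)\vp(\mu;y)\,\d y .
\ee
A variation of $h$ gives $\delta\log J_f=\int L(\la,\la)\,\delta h\,\d\la$, and a shift of $s$ has the same effect as replacing $h$ by a translate. Therefore
\be\label{trace}
\delta v=-\pa_s\int\vp^2\,\delta h\,\d\la,\qquad v=\int\vp^2f'w\,\d\la .
\ee

\emph{Step 2: a finite version of \eqref{sumrule}.} Replace $f$ by $tf$, $0\leq t\leq1$, in all these objects. Let $\vp_\la=\vp(\la;\cdot)$ and $\mathcal W=W(\vp_\mu,\vp_\la)=\vp_\mu\psi_\la-\vp_\la\psi_\mu$. Since $\mathcal W'=(\la-\mu)\vp_\la\vp_\mu$, we have
\[
\vp_\mu^2\,(\vp_\la^2)'=\frac12\Bigl(\vp_\la^2\vp_\mu^2+\frac{\mathcal W^2}{\la-\mu}\Bigr)' .
\]
Multiply the two identities in \eqref{trace}, integrate over $(s,\infty)$, and symmetrize in $\la,\mu$. This gives
\be\label{finite}
\pa_t\int_s^\infty v^2=v(s)\int fw\,\vp^2\,\d\la+t\iint k(\la,\mu)\,\mathcal W^2\,w(\la)w(\mu)\,\d\la\,\d\mu,
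\ee
where the right-hand side is evaluated at $s$, and
\[
k(\la,\mu):=\frac{f(\la)f'(\mu)-f(\mu)f'(\la)}{2(\la-\mu)}
\]
is smooth and supported in $I^2$. Let $\mathsf H$ be the Hilbert transform, with kernel $\frac1\pi(\la-\mu)^{-1}$. Then $\iint k=\pi\int f\,\mathsf Hf'=4\pi^2\|f\|_\HH^2$.

\emph{Step 3: the limit $s=-r^2\to-\infty$.} Put $\omega(\la)=\exp\i(\frac23r^3-\frac\pi4-r\la)$. Uniformly on $I$,
\[
\sqrt{\pi r}\,\mathsf A=\Re\omega+o(1),\qquad\sqrt{\pi/r}\,\mathsf A'=\Im\omega+o(1).
\]
Since $K=\pi(\mathsf A\mathsf H\mathsf A'-\mathsf A'\mathsf H\mathsf A)$, it follows that $K-\mathcal S_r\to0$ in operator norm on $L^2(I)$. Here $\mathcal S_r$ is the projection on the frequencies in $(-r,r)$, with kernel $\frac{\sin r(\la-\mu)}{\pi(\la-\mu)}$.

Let $\Pi_\pm$ be the projections on positive and negative frequencies, and let $b=\exp(-t\Pi_+f)$. Then $w|b|^2=1$. The function $b-1\in L^2$ has only positive frequencies, and $wb-1=\exp(t\Pi_-f)-1\in L^2$ has only negative ones. So $\Pi_+(hb)=1-b$. The operator $\bar\omega\,\mathcal S_r\,\omega$ projects on the frequencies in $(0,2r)$, and thus converges strongly to $\Pi_+$. Consequently, $(1+Kh)(\omega b)=\omega+o(1)$ in $L^2(I)$. As $\mathcal R$ is real and uniformly bounded,
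\[
\sqrt{\pi r}\,\vp=\Re(\omega b)+o(1),\qquad\sqrt{\pi/r}\,\psi=\Im(\omega b)+o(1)\qquad\text{in }L^2(I).
\]
Hence $\pi\mathcal W=\Im[(\omega b)(\la)\overline{(\omega b)(\mu)}]+o(1)$ in $L^2(I^2)$. By the Riemann--Lebesgue lemma, the double integral in \eqref{finite} tends to $\frac1{2\pi^2}\iint k=2\|f\|_\HH^2$. The other term is $O(r^{-2})$, by \eqref{trace}. Both terms are bounded uniformly in $t$. Integrating over $t\in[0,1]$, we obtain $\|v\|_2^2=\|f\|_\HH^2$.

\emph{Step 4: the spectral measure.} Let $t=1$, and consider the restriction $F_s$ of $F$ to $L^2(s,\infty)$, as a map into $L^2(w\,\d\la)$. By \eqref{Lint}, $F_s$ is bounded and $F_sF_s^*=Lw$. By \eqref{Lfacts}, this is an orthogonal projection in $L^2(w\,\d\la)$, so $F_s$ is a partial isometry. It is injective by Lemma~\ref{lem:rho}, which applies since $v\in L^2$. Hence $F_s$ is an isometry for every $s$, and \eqref{Parseval} holds with $\d\rho=w\,\d\la$.
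\end{proof}

\subsection{Proof of Theorem~\ref{thm:I}}\label{sec:proofI}

Let $v\in L^2$, and choose $v_n\in C_c^\infty$ with $v_n\to v$. By Proposition~\ref{prop:direct}, the spectral measure of $v_n$ is a multiple of $\e^{f_n}\d\la$, where $\|f_n\|_\HH=\|v_n\|_2$. By Lemmas~\ref{lem:rho} and~\ref{lem:exp}, the spectral measure of $v$ is $\e^f\d\la$ with $f_n\wto f$. So $\Phi$ is well defined, and
\be\label{ineq}
\|\Phi(v)\|_\HH\leq\|v\|_2 .
\ee
The same two lemmas, together with \eqref{ineq}, show that $v_n\wto v$ implies $\Phi(v_n)\wto\Phi(v)$.

Now let $f\in\HH$, and choose $f_n\in C_c^\infty$ with $f_n\to f$. Proposition~\ref{prop:inverse} provides $v_n$ with $\Phi(v_n)=f_n$ and $\|v_n\|_2=\|f_n\|_\HH$. A weak limit point $v$ of this sequence satisfies $\Phi(v)=f$ and $\|v\|_2\leq\|f\|_\HH$. By \eqref{ineq}, equality holds.

By Proposition~\ref{prop:unique}, $\Phi$ is injective. Hence it is a bijection, and \eqref{sumrule} holds for all $v$. If $f_n\wto f$, then $\Phi^{-1}(f_n)$ is bounded and its only possible weak limit point is $\Phi^{-1}(f)$. Finally, in a Hilbert space, weak convergence and convergence of norms imply strong convergence. So both maps are continuous in norm.\qed

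\subsection{Isospectral deformation and cKdV: proofs of Theorems~\ref{thm:II} and~\ref{thm:III}}\label{sec:flow}

\begin{proof}[Proof of Theorem~\ref{thm:II}(i)]
The energy identity and the continuity follow from \eqref{defV} and Theorem~\ref{thm:I}. Since the equation passes to the limit, it suffices to prove it for $f\in C_c^\infty$. In that case $J_f(X,T)=J_{f(T^{1/3}\cdot)}(T^{-1/3}X,1)$, so $V_f=\pa_X^2\log J_f$ by Proposition~\ref{prop:inverse}.

Choose $\zeta\in C_c^\infty$ with $\zeta\geq|\e^f-1|$, and put $\sigma=z_1\zeta+z_2(\zeta+1-\e^f)$ and $J=\det(1-\sigma K^\Ai_{X,T})$. After multiplication by $J^5$, equation \eqref{cKdV} for $\pa_X^2\log J$ is a polynomial identity in $J$ and its derivatives, which are entire in $(z_1,z_2)$. By Theorem~\ref{thm:CCR} it holds for small $z_1,z_2>0$. It therefore holds at $(z_1,z_2)=(-1,1)$, where $J=J_f>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:III} and of Theorem~\ref{thm:II}(iii)]
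First let $f\in C_c^\infty$. Put
\[
m(X,T):=\int f(\la)K^\Ai_{X,T}(\la,\la)\,\d\la,\qquad Q:=\log J_f-m=\log\E_{X,T}\,\e^{Z_f}.
\]
We have $\sqrt T\,\pa_Xm=-\int f(\la)\,\mathsf b_T(\la+X)\,\d\la$ with $\mathsf b_T(x)=T^{-1/6}\Ai(T^{-1/3}x)^2$. The function $y=\Ai^2$ satisfies $y'''=4xy'+2y$, so $(\pa_T+\frac1{12}\pa_x^3)\mathsf b_T=0$. As $T\to0$, $\mathsf b_T$ tends to $\frac1{2\pi}|x|^{-1/2}1_{x<0}$ as a tempered distribution. Hence $\sqrt T\,m$ solves the same linear equation, and $\sqrt T\,\pa_X^2m=\e^{-T\pa_X^3/12}U_f$. This proves \eqref{rep} for such $f$. Integrating \eqref{cKdV} twice from $X=+\infty$, we obtain
\be\label{Qeq}
\Bigl(\pa_T+\frac1{12}\pa_X^3\Bigr)\bigl(\sqrt T\,Q\bigr)=\frac{\sqrt T}2\int_X^\infty V_f(X',T)^2\,\d X' .
\ee

We next show that $Q$ is bounded for $X\in\R$ and bounded $T$. Let $K=K^\Ai_{X,T}$ and $w=\e^{tf}$, and define $L$ as in \eqref{Lfacts}. Then $P=\sqrt wL\sqrt w$ is the orthogonal projection on the range of $\sqrt wK$, and
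\[
Q=\int_0^1(1-t)\,\pa_t^2\log J_{tf}\,\d t,\qquad\pa_t^2\log J_{tf}=\|(1-P)fP\|_{\rm HS}^2 .
\]
Since $(1-P)fP=(1-P)\sqrt w\,(1-K)fK\,L\sqrt w$, we get
\[
0\leq Q\leq C_f\iint\bigl(f(\la)-f(\mu)\bigr)^2K(\la,\mu)^2\,\d\la\,\d\mu .
\]
The bounds $\Ai(x)^2\leq C|x|^{-1/2}$ and $\Ai'(x)^2\leq C(1+|x|^{1/2})$ give, for bounded $T$,
\[
(\la-\mu)^2K(\la,\mu)^2\leq C\langle\la-\mu\rangle^{\frac12}\bigl(1+|\la+X|^{-\frac12}+|\mu+X|^{-\frac12}\bigr).
\]
The squared difference quotient of $f$ is at most $C_f\langle\la-\mu\rangle^{-2}(1_I(\la)+1_I(\mu))$, with $I\supset\operatorname{supp}f$ a compact interval. So the double integral is bounded uniformly in $X$, as claimed.

Thus $\sqrt T\,Q\to0$ uniformly as $T\to0$, and we can solve \eqref{Qeq} by Duhamel's formula. The operator $\e^{-\tau\pa^3/12}$ is convolution with $(4/\tau)^{1/3}\Ai((4/\tau)^{1/3}x)$. It maps $1_{X<X'}$ to $\mathfrak a((4/\tau)^{1/3}(X-X'))$. This proves \eqref{Duhamel} for $f\in C_c^\infty$. The energy identity and $\int_0^T\frac{\d S}{2\sqrt{ST}}=1$ then give
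\be\label{subG}
0\leq\log\E_{X,T}\,\e^{Z_f}\leq c_0\|f\|_\HH^2 .
\ee

Applied to $\eps f$ with $\eps\to0$, this yields $\E_{X,T}Z_f^2\leq2c_0\|f\|_\HH^2$. So $f\mapsto Z_f$ extends to $\HH$. If $f_n\in C_c^\infty$ and $f_n\to f$, then $\e^{Z_{f_n}}$ is bounded in $L^2$ by \eqref{subG}, and hence $\E_{X,T}\e^{Z_{f_n}}\to\E_{X,T}\e^{Z_f}$. The right-hand side of \eqref{Duhamel} converges uniformly in $X$, by Theorem~\ref{thm:II}(i) and dominated convergence. Therefore \eqref{rep}, \eqref{Duhamel}, and \eqref{subG} hold for all $f\in\HH$.

By \eqref{rep} and \eqref{subG}, $\sqrt T\,V_f\to U_f$ in the sense of distributions as $T\to0$. The $L^2$ norms of $\sqrt T\,V_f$ and $U_f$ are equal, so the convergence is strong. This is Theorem~\ref{thm:II}(iii). Both limits in \eqref{Szego} now follow from \eqref{Duhamel} by dominated convergence, since $\mathfrak a(-\infty)=1$ and $\mathfrak a(+\infty)=0$.
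\end{proof}

It remains to show that arbitrary weak solutions are isospectral. For the KdV equation, unconditional uniqueness in $L^2$ is due to Zhou \cite{Zhou}, and the use of the diagonal Green's function to prove uniqueness appears in \cite{CKV}.

\begin{proof}[Proof of Theorem~\ref{thm:II}(ii)]
Let $\widetilde V(X,T)$ be locally Lipschitz in $T$, with values in the smooth functions supported in a fixed compact set. Let $\mathcal E$ be the left-hand side of \eqref{cKdV} evaluated at $\widetilde V$. Fix $\la\in\C_+$, and put $q(s)=-2T^{2/3}\widetilde V(T^{1/3}s,T)$ and $\mu=T^{-1/3}\la$. Then
\[
T\pa_Tq=-\tfrac1{12}q'''+\tfrac12qq'+\tfrac13sq'+\tfrac16q-2T^{\frac53}\mathcal E(T^{\frac13}s,T).
\]
By \eqref{vara}, with $g=g(s;\mu)$,
\[
T\frac{\d}{\d T}\log a(\mu;q)=\int g\Bigl(-\tfrac1{12}q'''+\tfrac12qq'+\tfrac13(s+\mu)q'+\tfrac16q\Bigr)\d s-2T^{\frac53}\int g\,\mathcal E(T^{\frac13}s,T)\,\d s .
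\]
Being a product of two solutions, $g$ satisfies $g'''=4(s+\mu+q)g'+2(1+q')g$. Hence
\[
-\int gq'''\,\d s=\int qg'''\,\d s=-\int g\bigl(6qq'+4(s+\mu)q'+2q\bigr)\d s,
\]
and the first integral above vanishes. If $\mathcal E=\pa_X\mathcal E_1+\mathcal E_2$, then \eqref{gbound} gives
\be\label{almost}
\Bigl|\frac{\d}{\d T}\log|a(\mu;q)|\Bigr|\leq C\bigl(\|\mathcal E_1\|_{L^1}+\|\mathcal E_2\|_{L^1}\bigr)
\ee
for almost every $T$ in a compact interval. Here $C$ depends only on $\la$, on the interval, and on $\sup_T\|\widetilde V\|_2$.

Now let $V$ be a weak solution. The equation shows that $V$ is locally Lipschitz in $T$ with values in $H^{-3}$. We take the representative which is weakly continuous in $L^2$. Let the superscript $\delta$ denote mollification in $X$ at scale $\delta$, and let $\zeta_R=\zeta(\cdot/R)$ be a smooth cutoff with $\zeta=1$ near $0$. We apply \eqref{almost} to $\widetilde V=\zeta_RV^\delta$, with
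\[
\mathcal E_1=\tfrac12\zeta_R\bigl((V^\delta)^2-(V^2)^\delta\bigr).
\]
Each term of $\mathcal E_2$ is of one of two kinds. It is either a derivative of $\zeta_R$ times a function in $L^2_X$, or $(\zeta_R^2-\zeta_R)V^\delta\pa_XV^\delta$. Since $\|\pa_X^k\zeta_R\|_2\to0$ for $k\geq1$, we have $\|\mathcal E_2\|_{L^1}\to0$ as $R\to\infty$ for fixed $\delta$. Moreover, $\sup_R\|\mathcal E_1\|_{L^1}\to0$ as $\delta\to0$. Both convergences hold for each $T$ and are dominated.

Put $f_T:=\Phi\bigl(T^{2/3}V(T^{1/3}\cdot,T)\bigr)(T^{-1/3}\cdot)$, and define $\tilde f_T$ in the same way from $\widetilde V$. As in the proof of Proposition~\ref{prop:direct}, $\log|a(\mu;q)|=-\frac12\mathcal P\tilde f_T(\la)$ for a suitable representative of $\tilde f_T$. Let $R\to\infty$ and then $\delta\to0$. By Theorem~\ref{thm:I}, $\tilde f_T\to f_T$ in $\HH$ for every $T$. So \eqref{almost} shows that $\mathcal Pf_T(\la)-\mathcal Pf_T(\i)$ does not depend on $T$, for any $\la\in\C_+$. Hence $f_T=f$ is constant in $\HH$, which means that $V=V_f$. Uniqueness of $f$ follows from Theorem~\ref{thm:I}.
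\end{proof}

\section{Asymptotics}\label{sec:asym}

In this section we prove Theorem~\ref{thm:IV}. We first describe the spectral measures of \eqref{Dirac}. We then show that they are the limits of rescaled spectral measures of Stark operators, and finally we compare the energies on the two sides of this limit.

\subsection{The limiting Dirac system}\label{sec:Dirac}

Let $A\in\DD$, and let $\Psi(r)$ be the fundamental matrix of \eqref{Dirac} at $\la=0$ with $\Psi(1)=I$. Then $\det\Psi=1$, and for $r\leq1$,
\be\label{Psibound}
\|\Psi(r)^{\pm1}\|\leq\exp\int_r^1|A|\leq\exp\Bigl(\|A\|_\DD\sqrt{\log(1/r)}\Bigr)\leq Cr^{-\frac14}.
\ee
The substitution $Y=\Psi z$ turns \eqref{Dirac} into the canonical system
\be\label{canonical}
\Omega\,\pa_rz=\la\,\Psi^\top\Psi\,z .
\ee
Its Hamiltonian $\Psi^\top\Psi$ is integrable near $0$ by \eqref{Psibound}. It has determinant $1$, so its trace is not integrable at $\infty$. A boundary condition is a vector $e\in\R^2\setminus\{0\}$, and we let $Y(\la;r)$ be the solution with $z(\la;0)=e$. By the spectral theory of canonical systems \cite[Chapter~3]{Remling}, there is a measure $\rho_{A,e}$ such that
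\be\label{ParsevalD}
\int_\R\Bigl(\int_0^\infty\gamma\cdot Y\,\d r\Bigr)^2\d\rho_{A,e}=\int_0^\infty|\gamma|^2\,\d r,\qquad\gamma\in C_c^\infty\bigl((0,\infty);\R^2\bigr).
\ee
The identity extends to all $\gamma\in L^2$ with bounded support, so this measure is unique by the argument of Lemma~\ref{lem:rho}. The measures $\rho_{A,e}$ are the spectral measures of \eqref{Dirac}. Rescaling $e$ multiplies $\rho_{A,e}$ by a positive constant. The rotations $\e^{\alpha\Omega}$ satisfy
\be\label{rotation}
\e^{\alpha\Omega}\,\Sigma(A)\,\e^{-\alpha\Omega}=\Sigma(\e^{2\i\alpha}A),
\ee
so, for constant $\alpha$, the pairs $(A,e)$ and $(\e^{2\i\alpha}A,\e^{\alpha\Omega}e)$ have the same spectral measure.

\begin{lemma}\label{lem:dB}
If $\rho_{A,e}=\rho_{\tilde A,\tilde e}$, then $\tilde A=\e^{2\i\alpha}A$ for a real constant $\alpha$.
\end{lemma}
\begin{proof}
We use de Branges' uniqueness theorem \cite{dB}, \cite[Theorem~5.1]{Remling}: the Weyl function of a canonical system on a half-line, with non-integrable trace, determines its Hamiltonian up to a reparametrization.

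Multiplying $\Psi$ on the right by a constant matrix in $SL_2(\R)$, we reduce to the boundary condition $(1,0)^\top$. The Hamiltonian is nonsingular, so the Weyl function has no linear term at infinity, and the spectral measure determines it up to a real constant. A further constant triangular factor removes this constant. The reparametrization is trivial, because both Hamiltonians have determinant $1$.

Hence $\tilde\Psi^\top\tilde\Psi=(\Psi C)^\top\Psi C$ for some constant $C\in SL_2(\R)$. This means that $\tilde\Psi=\e^{\alpha(r)\Omega}\Psi C$ with $\alpha$ locally absolutely continuous. Comparing the equations for $\Psi$ and $\tilde\Psi$, we find $\Sigma(\tilde A)=\Sigma(\e^{2\i\alpha}A)-\alpha'I$. Taking traces gives $\alpha'=0$.
\end{proof}

\subsection{Homogenization of the Stark equation}

Let $v_n$ be bounded in $L^2$, let $T_n\to\infty$, and put $\eps=\eps_n=T_n^{-1/3}$. For $s<0$ we use the variable $r=\eps\sqrt{|s|}$, and we define
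\be\label{defun}
u_n(r):=-\frac2\eps\,v_n\Bigl(-\frac{r^2}{\eps^2}\Bigr),\qquad\Theta_n(r):=\frac23T_nr^3-\frac\pi4,\qquad f_n:=\Phi(v_n)(\eps\,\cdot).
\ee
Then
\be\label{norms}
\|u_n\|_\DD^2=2\int_{-\infty}^0v_n^2\,\d s,\qquad\|f_n\|_\HH=\|v_n\|_2 .
\ee
Let $\vp_n$ be a normalized solution for $v_n$, and let $\mathbf b=(\Ai(s),\Bi(s))^\top$. Define $Y_n(\la;r)$ by
\[
\vp_n(\eps\la;s)=Y_n\cdot\mathbf b,\qquad\vp_n'(\eps\la;s)=Y_n\cdot\mathbf b' .
\]
We scale $\vp_n$ so that $e_n:=Y_n(0;1)$ is a unit vector.

\begin{lemma}\label{lem:hom}
Suppose that $e_n\to e$, and that $u_n\wto A_0$ and $u_n\e^{-2\i\Theta_n}\wto A_1$ in $\DD$. Put $\alpha(r)=\int_1^rA_0$ and $A=\e^{2\i\alpha}A_1$. Then $f_n$ converges weakly in $\HH$, and $\rho_{A,e}=\e^f\d\la$ for a representative $f$ of the limit.
\end{lemma}
\begin{proof}
Variation of constants, with $W(\Ai,\Bi)=1/\pi$, gives the exact equation
\be\label{Yn}
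\Omega\,\pa_rY_n=(\la+u_n)\,\beta_n\beta_n^\top Y_n,\qquad\beta_n:=(2\pi r/\eps)^{\frac12}\,\mathbf b .
\ee
The vector $\beta_n$ is uniformly bounded for $r\geq\eps$. It equals $\sqrt2(\cos\Theta_n,-\sin\Theta_n)^\top+o(1)$ locally uniformly on $(0,\infty)$. Thus $\beta_n\beta_n^\top=I+\Sigma(\e^{-2\i\Theta_n})+o(1)$, and, in $L^2_{\rm loc}(0,\infty)$,
\[
\beta_n\beta_n^\top\wto I,\qquad u_n\beta_n\beta_n^\top\wto A_0I+\Sigma(A_1).
\]
Let $\Psi_n$ be the fundamental matrix of \eqref{Yn} at $\la=0$ with $\Psi_n(1)=I$, and let $\Psi$ be that of \eqref{Dirac} with potential $A$. By \eqref{rotation}, $\Psi_n\to\e^{-\alpha\Omega}\Psi$ locally uniformly. As in \eqref{Psibound}, $\|\Psi_n(r)^{\pm1}\|\leq Cr^{-1/4}$ for $\eps\leq r\leq1$.

The vector $z_n=\Psi_n^{-1}Y_n$ solves the canonical system with Hamiltonian $\Psi_n^\top\beta_n\beta_n^\top\Psi_n$, and $z_n(0;r)=e_n$ for all $r$. This Hamiltonian is $O(r^{-1/2})$ on $[\eps,1]$, and it converges weakly in $L^2_{\rm loc}(0,\infty)$ to $\Psi^\top\Psi$. At $r=\eps$, that is, at $s=-1$, Lemma~\ref{lem:phi}(a) and Cauchy's estimate give, for bounded $\la$,
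\[
|Y_n(\la;\eps)-Y_n(0;\eps)|\leq C\eps\,|Y_n(0;\eps)| .
\]
Therefore $z_n(\la;\eps)=e_n+O(\eps^{1/2})$. It follows that $z_n$ converges to the solution of \eqref{canonical} with $z(\la;0)=e$. Hence $Y_n\to\e^{-\alpha\Omega}Y$ locally uniformly in $\la$ and $r>0$.

Given $\gamma\in C_c^\infty((0,\infty);\R^2)$, we apply \eqref{Parseval} to $\gamma_n(s):=(\pi\eps)^{1/2}\gamma(r)\cdot\mathbf b(s)$. After the change of variables, it reads
\be\label{Parsevaln}
\int_\R\Bigl(\int_0^\infty\gamma\cdot\beta_n\beta_n^\top Y_n\,\d r\Bigr)^2\d\rho_n(\la)=\int_0^\infty(\gamma\cdot\beta_n)^2\,\d r,
\ee
where $\d\rho_n=c_n\e^{f_n}\d\la$ and $c_n>0$ does not depend on $\gamma$. If a factor $\la^2$ is inserted on the left of \eqref{Parsevaln}, the integral becomes $\eps^{-2}\|(H_0-2v_n)\gamma_n\|_2^2$.

We claim that this quantity is bounded. The support of $\gamma_n$ has length $O(\eps^{-2})$, and on it $\pa_s^k\gamma=O(\eps^{2k})$, $\mathbf b=O(\eps^{1/2})$, and $\mathbf b'=O(\eps^{-1/2})$. So
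\[
H_0\gamma_n=-(\pi\eps)^{\frac12}\bigl(2\pa_s\gamma\cdot\mathbf b'+\pa_s^2\gamma\cdot\mathbf b\bigr)
\]
has norm $O(\eps)$. Also $\|2v_n\gamma_n\|_2^2=\eps^2\int u_n^2(\gamma\cdot\beta_n)^2\,\d r=O(\eps^2)$, which proves the claim.

As in the proof of Lemma~\ref{lem:rho}, the measures $\rho_n$ are locally uniformly bounded, and every vague limit point satisfies \eqref{ParsevalD} with $\e^{-\alpha\Omega}Y$ in place of $Y$. By density of the test functions, the rotation can be absorbed in $\gamma$. So $\rho_n\to\rho_{A,e}$, and Lemma~\ref{lem:exp} completes the proof.
\end{proof}

For Dirac potentials which are regular at the origin, equality in the next statement is a continuous version of the strong Szeg\H o theorem; see \cite{Denisov}. We deduce the inequality in $\DD$ from Theorem~\ref{thm:I}.

\begin{proposition}\label{prop:Dirac}
For all $A\in\DD$ and $e\neq0$, we have $\rho_{A,e}=\e^f\d\la$ with $f\in\HH$ and $\|f\|_\HH\leq\|A\|_\DD$.
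\end{proposition}
\begin{proof}
Suppose first that $A=0$ on $(0,\delta)$. After a constant rotation and a rescaling of $e$, we may assume that $\Psi(\delta)e$ is parallel to $(1,0)^\top$ and that $|e|=1$. Take $T_n\to\infty$. Define $v_n$ by $v_n=0$ for $s>0$ and by $u_n=2\,\Re(A\e^{2\i\Theta_n})$ in \eqref{defun}. By the Riemann--Lebesgue lemma,
\[
u_n\wto0,\qquad u_n\e^{-2\i\Theta_n}\wto A,\qquad\|v_n\|_2\to\|A\|_\DD .
\]
For $r\leq\delta$, $\vp_n(0;s)$ is a multiple of $\Ai(s)$. So $\Psi_n(\delta)e_n$ is parallel to $(1,0)^\top$. As $\Psi_n(\delta)\to\Psi(\delta)$, we have $e_n\to e$ for a suitable choice of signs. The claim now follows from Lemma~\ref{lem:hom} and \eqref{norms}.

In general, let $A_\delta=A\,1_{r>\delta}$. The corresponding fundamental matrices equal $\Psi$ for $r\geq\delta$, and they satisfy \eqref{Psibound} uniformly in $\delta<1$. Hence the solutions with boundary condition $e$ converge to $Y$ locally uniformly as $\delta\to0$. For a fixed $\gamma$, the integral in \eqref{ParsevalD} with an extra factor $\la^2$ equals $\|\Omega\,\pa_r\gamma-\Sigma(A_\delta)\gamma\|_2^2$, which is bounded. As before, $\rho_{A_\delta,e}\to\rho_{A,e}$ vaguely, and we conclude by Lemma~\ref{lem:exp}.
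\end{proof}

\subsection{Proof of Theorem~\ref{thm:IV}}

Let $f\in\HH$, let $T_n\to\infty$ be arbitrary, and take $v_n=v_{T_n}$ as in \eqref{defV}. Then
\[
f_n=f,\qquad u_n(r)=-2T_nV_f(-T_nr^2,T_n).
\]
Along a subsequence, the hypotheses of Lemma~\ref{lem:hom} hold. So $\e^f\d\la$ is a spectral measure of \eqref{Dirac} with $A=\e^{2\i\alpha}A_1$. By Lemma~\ref{lem:dB}, this determines $A$ up to a constant phase.

Expanding the square and using the Riemann--Lebesgue lemma, we find
\be\label{Bessel}
\bigl\|u_n-A_0-2\,\Re(A_1\e^{2\i\Theta_n})\bigr\|_\DD^2=\|u_n\|_\DD^2-\|A_0\|_\DD^2-2\|A_1\|_\DD^2+o(1).
\ee
Proposition~\ref{prop:Dirac}, \eqref{Bessel}, and \eqref{norms} give the chain
\[
\|f\|_\HH^2\leq\|A_1\|_\DD^2\leq\|A_1\|_\DD^2+\tfrac12\|A_0\|_\DD^2\leq\liminf_{n\to\infty}\int_{-\infty}^0v_n^2\,\d s\leq\|v_n\|_2^2=\|f\|_\HH^2 .
\]
All these inequalities must be equalities. Hence $A_0=0$, $A=A_1$, and $\|A\|_\DD=\|f\|_\HH$. Moreover, $\int_0^\infty v_n^2\,\d s\to0$, and the left-hand side of \eqref{Bessel} tends to $0$. In the variable $X=-T_nr^2$, these two statements are \eqref{longtime} along the subsequence, with a constant phase.

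Now fix one representative of $A$, and for each $T$ let $\theta(T)$ minimize the $L^2$ norm of the error in \eqref{longtime}. We have shown that every sequence $T_n\to\infty$ has a subsequence along which this minimum is $o(T^{-1/2})$. This proves \eqref{longtime}.

Finally, given $A\in\DD$, choose any $e\neq0$ and let $f$ be as in Proposition~\ref{prop:Dirac}. Then $\e^f\d\la$ is a spectral measure of \eqref{Dirac} with potential $A$, so $A$ arises from $f$.\qed

\end{document}
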